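# On Shafarevich's Conjecture up to an Unramified Extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximal unramified extension of $\mathbb Q^{\rm ab}$ has free absolute Galois group, as does the maximal tamely ramified extension of any number field. Both results come from a profinite Riemann existence theorem for number fields, which identifies these groups with free products of inertia groups taken at all primes. The arithmetic input is a local-global principle with a splitting condition at every prime.

## §1: Introduction.

This paper determines the absolute Galois groups of certain infinite algebraic extensions of $\mathbb Q$ that are defined by restricting ramification at every prime. The motivation is Shafarevich's conjecture that $G_{\mathbb Q^{\rm ab}}$, the commutator subgroup of $G_{\mathbb Q}$, is a free profinite group. Its analogs for global function fields are theorems ([Ha1], [Po1], [Ha2, Theorem 4.1]). Their proofs depend on patching over a large field of constants, and no substitute for this is known over $\mathbb Q^{\rm ab}$.

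Let $M$ be the maximal unramified extension of $\mathbb Q^{\rm ab}$. Every prime of $\mathbb Q^{\rm ab}$ splits completely in $M$, so the two fields have the same completions. In Theorem 4.2 we show that $M$ is large and that $G_M$ is free of countable rank. Equivalently, *the commutator subgroups of the decomposition groups in $G_{\mathbb Q}$ generate a free profinite group.* The same theorem applies to the maximal cyclotomic and maximal abelian extensions of any number field. In Theorem 4.3 we show that the wild inertia groups also generate a free profinite group.

Only a small part of $M$ is needed to obtain freeness. Theorem 4.4 gives a subextension $M_0/\mathbb Q^{\rm ab}$ whose Galois group is a product of alternating groups, such that both $G_{M_0}$ and ${\rm Gal}(M/M_0)$ are free.

The first two results follow from a more precise one, Theorem 4.1. Prescribe a Galois extension $\Lambda_v$ of each completion $K_v$ of a number field $K$. Assume that one $\Lambda_v$ is algebraically closed, and that almost all of them contain the quadratic extension of $K_v^{\rm nr}$. Then the normal subgroup of $G_K$ generated by the groups $G_{\Lambda_v}$ is a free profinite product of conjugates of those groups.

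Two kinds of free product theorem were known. The number-theoretic Riemann existence theorem [NSW, §10.5] allows infinitely many primes, but it concerns pro-$p$ quotients and is proved by cohomology. The theorems of Fried–Haran–Völklein and Pop ([FHV], [Po2]; see also [HJP]) concern the whole profinite group, but impose conditions at only finitely many places. Theorem 4.1 treats the whole group and all places together. Similarly, Iwasawa [Iw] and Uchida [Uc] showed that the maximal prosolvable quotients of $G_{\mathbb Q^{\rm ab}}$ and ${\rm Gal}(M/\mathbb Q^{\rm ab})$ are free prosolvable. Fried and Völklein [FV] found a free normal subgroup of $G_{\mathbb Q}$ with quotient $\prod S_n$. Its fixed field is PAC and so has algebraically closed completions. Theorem 4.4 is an unramified counterpart of their result.

The key step is to strengthen the local-global principle of Rumely and Moret-Bailly ([Ru], [MB1]). That principle produces integral points with prescribed behavior at finitely many places, but it does not control their fields of definition elsewhere. We move such a point in a linear system on a curve until no three of its conjugates meet modulo any remaining prime. This is possible because triple points occur in codimension two. The remaining ramification indices are then at most $2$, and so they are absorbed by cyclotomic fields. Absorbing ramification in this way goes back to the construction of unramified $A_n$-extensions of quadratic fields [Ya]; see also [KK]. For global function fields, Tamagawa [Ta] proved an unramified form of the local-global principle.

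We do not prove Shafarevich's conjecture itself, since our method does not descend through the alternating extensions in Theorem 4.4. Nor do we settle the question about $k(x,y)^{\rm ab}$ raised in [Ha2].

Section 2 gives criteria for a profinite group to be a free product (Theorem 2.2) and for such a product to be free (Proposition 2.3). Section 3 proves the local-global principle (Theorem 3.3) and applies it to embedding problems (Proposition 3.5). Section 4 combines these. Throughout, "almost all" means all but finitely many.

## Section 2. Profinite groups.

Homomorphisms are continuous, subgroups are closed, and generation is topological. A *finite embedding problem* for a profinite group $\Pi$ is a pair of epimorphisms $(\alpha:\Pi\to G,\ f:\Gamma\to G)$ with $\Gamma$ finite. We always write $N=\ker f$. A *weak solution* is a homomorphism $\beta:\Pi\to\Gamma$ with $f\beta=\alpha$, and a *proper solution* is a surjective one.

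The group $\Pi$ is *projective* if weak solutions always exist. Free profinite groups are projective, and so are subgroups of projective groups [FJ, §22.4]. By Iwasawa's theorem [Iw, p. 567], a countably based profinite group is free of countably infinite rank if every finite embedding problem for it has a proper solution.

Fix a countable index set, and for each index $i$ fix a countably based profinite group $\Pi_i$ and a Cantor space $T_i$. A *family* with values in a profinite group $\Gamma$ is a collection of continuous maps $\psi_i:T_i\times\Pi_i\to\Gamma$ with two properties:

- each $\psi_{i,t}=\psi_i(t,\cdot)$ is a homomorphism;
- every open normal subgroup of $\Gamma$ contains the image of $\psi_i$ for almost all $i$.

For finite $\Gamma$, this says that $\psi_{i,t}$ is locally constant in $t$ and is trivial for almost all $i$. The *free product*
$$P=\coprod_i\ \coprod_{t\in T_i}\Pi_i$$
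is the profinite group whose homomorphisms to $\Gamma$ are the families with values in $\Gamma$. It is the completion of the abstract free product with respect to the families with values in finite groups. It is generated by its factors. It is countably based, since each finite group receives only countably many families.

Given a normal subgroup $N\subset\Gamma$, call $\psi,\psi':P\to\Gamma$ *$N$-equivalent* if each $\psi'_{i,t}$ is conjugate to $\psi_{i,t}$ by an element of $N$. For finite $\Gamma$, these elements can be chosen to be locally constant in $t$.

Given $\phi:P\to\Pi$ and a collection $c$ of continuous maps $c_i:T_i\to\Pi$, define $\phi^c:P\to\Pi$ by
$$\phi^c_{i,t}(u)=c_i(t)\,\phi_{i,t}(u)\,c_i(t)^{-1}.$$
For an open normal subgroup $U\subset\Pi$, call the pair $(c,U)$ *good* if $\phi^c$ maps $P$ onto $\Pi/U$.

**Lemma 2.1.** *Suppose that the conjugates of $\phi(P)$ generate $\Pi$. Let $(c,U)$ be good, and let $U'\subset U$ be open and normal in $\Pi$. Then $(c',U')$ is good for some $c'\equiv c \pmod U$.*

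*Proof.* Modulo $U'$, the map $\phi^c_i$ is trivial for almost all $i$. For each remaining $i$, partition $T_i$ into finitely many non-empty clopen sets on which $\phi^c_{i,t}$ is constant modulo $U'$. Divide each of these into $(U:U')$ non-empty clopen pieces. Obtain $c'$ by multiplying $c$ on the left, on these pieces, by the respective members of a set of coset representatives of $U/U'$.

Let $H$ and $H'$ be the images of $\phi^c$ and $\phi^{c'}$ in $\Pi/U'$. Then $H'$ is generated by the $U$-conjugates of $H$, so it is normalized by both $H$ and $U/U'$. These two groups generate $\Pi/U'$, because $(c,U)$ is good. Thus $H'$ is normal, and the hypothesis gives $H'=\Pi/U'$. ∎

The next proof is a back-and-forth argument of the kind used in [Iw] and [HJP].

**Theorem 2.2.** *Let $\Pi$ be countably based, and let $\phi:P\to\Pi$ satisfy:*

*a) The conjugates of $\phi(P)$ generate $\Pi$.*

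*b) For every $c$, every finite embedding problem $(\alpha,f)$ for $\Pi$, and every epimorphism $\psi:P\to\Gamma$ with $f\psi=\alpha\phi^c$, there is a proper solution $\beta$ such that $\beta\phi^c$ is $N$-equivalent to $\psi$.*

*Then $\phi^c$ is an isomorphism for some $c$.*

*Proof.* Let $(c,U)$ be good and let $Q\subset P$ be open and normal. We claim that there is a good pair $(c',U')$ with
$$U'\subset U,\qquad c'\equiv c\pmod U,\qquad (\phi^{c'})^{-1}(U')\subset Q.$$
We may assume that $Q\subset(\phi^c)^{-1}(U)$. Apply (b) with $G=\Pi/U$ and $\Gamma=P/Q$, where $\alpha$ and $\psi$ are the quotient maps and $f$ is induced by $\phi^c$. The resulting $\beta$ is surjective, so $\beta(U)=N$. The conjugating elements therefore lift to locally constant maps $T_i\to U$. Multiplying $c$ by these gives $c'$ with $\beta\phi^{c'}=\psi$. Taking $U'=\ker\beta$ proves the claim.

Starting from the good pair $(1,\Pi)$, apply Lemma 2.1 and the claim alternately, running through bases of open normal subgroups of $\Pi$ and $P$. This gives good pairs $(c^{(k)},U_k)$, where the $U_k$ decrease to $1$ and $c^{(k+1)}\equiv c^{(k)}\pmod{U_k}$. The $c^{(k)}$ converge uniformly to some $c$, and $\phi^c$ agrees with $\phi^{c^{(k)}}$ modulo $U_k$. So $\phi^c$ is surjective, and its kernel lies in every open normal subgroup of $P$. ∎

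**Proposition 2.3.** *The group $P$ is free of countably infinite rank if and only if every $\Pi_i$ is projective and, for each prime $\ell$, some $\Pi_i$ has a quotient of order $\ell$.*

*Proof.* The conditions are necessary because each factor is a retract of $P$ and the factors generate $P$.

Conversely, let $(\alpha,f)$ be a finite embedding problem for $P$. Each $\alpha_{i,t}$ lifts to $\Gamma$, by projectivity. Let $\Gamma_1$ be generated by the images of all lifts of all the $\alpha_{i,t}$. Then $\Gamma_1N=\Gamma$ and $N$ normalizes $\Gamma_1$. Hence $\Gamma_1$ is normal, and $\Gamma\to G\times\Gamma/\Gamma_1$ is surjective.

If $\Gamma_1\ne\Gamma$, the second condition gives a non-trivial $\chi:\Pi_i\to\Gamma/\Gamma_1$ for some $i$. A lift of $(\alpha_{i,t},\chi)$ to $\Gamma$ is then a lift of $\alpha_{i,t}$ whose image is not in $\Gamma_1$, a contradiction.

So $\Gamma$ is generated by the images of finitely many lifts $\theta_j$. Since $\alpha$ is locally constant and the $T_i$ have no isolated points, there are disjoint non-empty clopen sets on which $\alpha_{i,t}=f\theta_j$. Put $\beta_{i,t}=\theta_j$ on these sets. Elsewhere choose lifts that are locally constant in $t$ and trivial for almost all $i$. Then $\beta$ is a proper solution, and Iwasawa's theorem applies. ∎

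## Section 3. Field arithmetic.

Let $K$ be a number field. For each place $v$ fix an embedding $\bar K\subset\bar K_v$, which identifies $G_{K_v}$ with a decomposition group $D_v\subset G_K$. For finite $v$, let $I_v$ be the inertia group, $k_v$ the residue field, and $K_v^{\rm nr}$ the maximal unramified extension of $K_v$. If $v$ is odd, then $K_v^{\rm nr}$ has a unique quadratic extension.

Call a collection $\Lambda$ of Galois extensions $\Lambda_v/K_v$, one for each place, *admissible* if:

(i) for almost all $v$, the field $\Lambda_v$ contains the quadratic extension of $K_v^{\rm nr}$;

(ii) $\Lambda_{v_0}=\bar K_{v_0}$ for some place $v_0$.

Fix such a $\Lambda$ and $v_0$. Put $\Pi_v=G_{\Lambda_v}$, a normal subgroup of $D_v$. Let $K^\Lambda$ be the fixed field of the normal subgroup of $G_K$ generated by all the $\Pi_v$. It consists of the algebraic numbers all of whose $K$-conjugates lie in every $\Lambda_v$. For finite $v$, let $R_v$ be the valuation ring of $\Lambda_v$.

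The letter $S$ denotes a finite set of places that contains $v_0$, the archimedean places, and at least one other place. We write $S^*=S-\{v_0\}$, and $O_S$ for the ring of $S$-integers. Strong approximation is always used with $v_0$ omitted.

Let $V$ be a smooth geometrically irreducible $K$-variety, with a model $\mathcal V$ over some $O_S$. A *local datum* on $V$ consists of non-empty, open, $D_v$-stable subsets $\Omega_v\subset V(\Lambda_v)$ for all $v\ne v_0$, such that $\Omega_v\supset\mathcal V(R_v)$ for almost all $v$. This notion does not depend on the model. A *solution* is a point of $V(\bar K)$ all of whose $K$-conjugates lie in every $\Omega_v$.

Suppose that $\pi:V'\to V$ is a morphism of such varieties and that every $\pi^{-1}(\Omega_v)\subset V'(\Lambda_v)$ is non-empty. Then these sets form a local datum on $V'$, and $\pi$ carries solutions to solutions. This applies to every dense open subset $V'\subset V$, since each $\Omega_v$ is Zariski dense by the implicit function theorem.

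We use the following form of Moret-Bailly's theorem [MB1, Théorème 1.3].

> *Let $\mathcal X$ be a smooth separated $O_S$-scheme of finite type, surjective over ${\rm Spec}\,O_S$, with geometrically irreducible generic fiber. For $v\in S^*$, let $L_v/K_v$ be finite Galois, and let $\Omega'_v\subset\mathcal X(L_v)$ be non-empty, open and Galois-stable. Then $\mathcal X$ has a point over the integral closure of $O_S$ in $\bar K$ all of whose $K$-conjugates lie in $\Omega'_v$, for every $v\in S^*$.*

The first lemma is a known form of Ekedahl's sieve (see [Ek2], [CX]). We include its short proof.

**Lemma 3.1.** *Let $W\subset\mathbb A^r_{O_S}$ be closed, with generic fiber of codimension at least $2$. Assume that $W(k_v)\ne k_v^r$ for all $v\notin S$. For $v\in S^*$, let $U_v\subset K_v^r$ be non-empty and open. Then some $h\in O_S^r$ lies in each $U_v$ and has reduction outside $W$ at every $v\notin S$.*

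*Proof.* We may enlarge $S$: at a new place, let $U_v$ be the residue class of a point outside $W$. So we may assume that $W_K\neq\emptyset$, since otherwise strong approximation suffices.

After a linear change of coordinates, the ideal of $W_K$ contains a polynomial $f_1$ that is monic in $x_r$, say of degree $e$. Since $\dim W_K\le r-2$, it also contains a non-zero polynomial $f_2(x_1,\dots,x_{r-1})$. Enlarge $S$ so that the change of coordinates is invertible over $O_S$, both polynomials lie in the ideal of $W$, and $|k_v|>e$ for $v\notin S$. Shrink each $U_v$ to a product $U'_v\times U''_v\subset K_v^{r-1}\times K_v$ such that $f_2$ has no zero on $U'_v$.

By strong approximation, choose $h'\in O_S^{r-1}$ lying in all the $U'_v$. Only finitely many $v\notin S$ divide $f_2(h')$. At each of them, $f_1(h',x_r)$ has a non-root in $k_v$. Choose $h_r\in O_S$ lying in all the $U''_v$ and reducing to these non-roots. Then $h=(h',h_r)$ is as required. ∎

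**Lemma 3.2.** *Given a local datum on $V$, there are a smooth affine geometrically irreducible $K$-curve $C$ and a morphism $\pi:C\to V$ such that $\pi(C(\Lambda_v))$ meets $\Omega_v$ for every $v\ne v_0$.*

*Proof.* Replace $V$ by a suitable dense open subset of $V\times\mathbb A^1$. Then there is a finite étale surjection $\varphi:V\to\{p\ne0\}\subset\mathbb A^m$, for some polynomial $p$ and some $m\geq1$. After a linear change of coordinates and a scaling, $x_1^{\deg p}$ has coefficient $1$ in $p$. Choose $S$ so that $p$ has coefficients in $O_S$, the cover extends to a finite étale cover $\mathcal V$ of ${\rm Spec}\,O_S[x_1,\dots,x_m,1/p]$, and for $v\notin S$ we have $\Omega_v\supset\mathcal V(R_v)$ and $\Lambda_v\supset K_v^{\rm nr}$.

For $v\in S^*$, pick $x_v\in\Omega_v$ and a generator $t_v$ of $K_v(x_v)/K_v$. Take $e\ge2$ exceeding the degrees of these extensions. Let $B\cong\mathbb A^{me}$ be the space of tuples $\xi=(\xi_1,\dots,\xi_m)$ of polynomials in $t$, with $\xi_1$ monic of degree $e$ and the others of degree less than $e$. For such a tuple, $p(\xi(t))$ is monic. Put
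$$C_\xi=\{(t,x)\in\mathbb A^1\times V:\ \xi(t)=\varphi(x)\}.$$
This is a non-empty affine curve, étale over $\mathbb A^1$. Let $\pi$ be its projection to $V$.

Suppose that $\xi\in B(O_S)$ and $v\notin S$. The ring $R_v$ is henselian with algebraically closed residue field. Hence $p(\xi(t))$ is a unit for some $t\in R_v$, and then $\xi(t)$ lifts to $\mathcal V(R_v)$. So the required condition holds at $v$.

For $v\in S^*$, some $\xi_v\in B(K_v)$ satisfies $\xi_v(t_v)=\varphi(x_v)$, by the choice of $e$. Since $\varphi$ is open on $K_v(t_v)$-points, the condition at $v$ holds for all $\xi$ near $\xi_v$.

By strong approximation, it remains to show that $C_\xi$ is geometrically irreducible for $\xi$ in a dense open subset of $B$. Let $\mathcal C\to B$ be the total family. Then $\mathcal C\times_B\mathcal C$ is étale over $B\times\mathbb A^2$, so its locus $t_1\ne t_2$ is dense. Since $e\ge2$, that locus is an affine space bundle over $\{t_1\ne t_2\}\times V\times V$. Thus $\mathcal C\times_B\mathcal C$ is geometrically irreducible.

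So for the generic point $\eta$ of $B$, the product $C_\eta\times_\eta C_\eta$ is irreducible. This forces the field of constants of $C_\eta$ to be $K(\eta)$. Hence $C_\eta$ is geometrically irreducible, and so are the fibers over a dense open set. ∎

**Theorem 3.3.** *Let $\Lambda$ be admissible, and let a local datum be given on a smooth geometrically irreducible $K$-variety $V$. Then for arbitrarily large $n$, there is a Galois extension $E/K$ with group $S_n$, contained in $K^\Lambda$, such that $V(E)$ contains a solution.*

*Proof.* By Lemma 3.2, we may assume that $V=C$ is an affine curve. Let $\bar C$ be its smooth completion, of genus $g$, and let $z\ge1$ be the degree of the reduced divisor $\bar C-C$.

Choose $S$ so that $O_S$ is a principal ideal domain and $\bar C$ has a smooth projective model $\bar{\mathcal C}$ with geometrically connected fibers. Let $\mathcal Z$ be the closure of $\bar C-C$, and put $\mathcal C=\bar{\mathcal C}-\mathcal Z$. Enlarge $S$ so that each $v\notin S$ is odd, satisfies the condition in (i), and has $|k_v|>2g+3$ and $\Omega_v\supset\mathcal C(R_v)$.

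For $v\in S^*$, choose a finite Galois extension $L_v/K_v$ inside $\Lambda_v$ such that $\Omega'_v=\Omega_v\cap C(L_v)$ is non-empty. Apply Moret-Bailly's theorem to $\mathcal C$ repeatedly, each time deleting from $\Omega'_v$ the conjugates of the points already found. We obtain a reduced effective divisor of arbitrarily large degree
$$n\ge3(z+2g+1)$$
whose geometric points lie in every $\Omega'_v$, and whose closure $\Delta_0$ in $\bar{\mathcal C}$ misses $\mathcal Z$.

Let $s_0$ be the canonical section of $\mathcal L=\mathcal O(\Delta_0)$. Since $n-z>2g-2$, the module $H=H^0(\bar{\mathcal C},\mathcal L(-\mathcal Z))$ is free, say of rank $r$, and its formation commutes with base change. Regard it as $\mathbb A^r_{O_S}$. For each point $h$ of this space, $s_0+h$ is nowhere zero on $\mathcal Z$. Its divisor $\Delta_h$ therefore has degree $n$ and lies in $\mathcal C$. The Riemann–Roch theorem and the bound on $n$ give:

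$(*)$ If $A$ is an effective divisor of degree at most $2n/3$ on a fiber of $\mathcal C$, then the affine-linear map $h\mapsto(s_0+h)|_A$ is surjective.

Note that $2n/3\ge4$.

*Step 1: Triple points.* Let $W\subset\mathbb A^r_{O_S}$ be the set of $h$ for which $\Delta_h$ has a geometric point of multiplicity at least $3$. It is closed, since $\bar{\mathcal C}$ is proper. By $(*)$, a triple point at a given location imposes three independent conditions. So $W_K$ has codimension at least $2$.

Let $v\notin S$ and $q=|k_v|$. If $h\in W(k_v)$, then $\Delta_h\ge3y$ for some closed point $y$ of the fiber, of degree $\delta\le n/3$. By $(*)$, the proportion of $h\in k_v^r$ satisfying the weaker condition $\Delta_h\ge2y$ is $q^{-2\delta}$. By the Weil bound, there are at most $(2g+2)q^\delta$ closed points of degree $\delta$. Therefore
$$\frac{|W(k_v)|}{q^r}\le\sum_{\delta\ge1}(2g+2)q^{-\delta}=\frac{2g+2}{q-1}<1.$$
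This bound does not involve $n$, which is why $S$ could be chosen before $\Delta_0$. Thus $W$ satisfies the hypotheses of Lemma 3.1.

*Step 2: Monodromy.* Over the open subset of $\mathbb A^r_K$ where they are reduced, the divisors $\Delta_h$ form an étale cover of degree $n$. By $(*)$, the triples $(h,y_1,y_2)$ with $y_1\ne y_2$ in $\Delta_h$ form an affine space bundle over $C\times C$ minus the diagonal. So the geometric monodromy group is doubly transitive.

Again by $(*)$, the $h$ with a multiple point form a locus of codimension $1$. Those with a triple point or two double points have codimension $2$. Hence some geometric $\Delta_h$ has one double point and is otherwise reduced. The total space $\{(h,y):y\in\Delta_h\}$ is smooth, being an affine space bundle over $C$. So the local monodromy at this $h$ is a transposition, and the geometric monodromy group is $S_n$.

By the Chebotarev theorem for varieties [Ek1], for almost all $v$ every conjugacy class of $S_n$ is the Frobenius class of a reduced $\Delta_h$ with $h\in k_v^r$. Choose one such pair $(v,h)$ for each class, using distinct places outside $S$.

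*Step 3: The choice of $h$.* For $v\in S^*$, the implicit function theorem gives a neighborhood $U_v$ of $0$ in $K_v^r$ on which $\Delta_h$ consists of $n$ distinct points of $\Omega'_v$. Apply Lemma 3.1, after adjoining to $S$ the places from Step 2 with their chosen residue classes. For the original set $S$, we obtain an $h\in O_S^r$ that meets all these conditions and avoids $W$ at every $v\notin S$.

The scheme $\Delta_h\subset\mathcal C$ is finite and flat over $O_S$. For $v\notin S$, its base change to the valuation ring of $K_v^{\rm nr}$ is a disjoint union of schemes of rank at most $2$. Its $\bar K_v$-points are therefore integral, and are defined over the quadratic extension of $K_v^{\rm nr}$. So they lie in $\mathcal C(R_v)\subset\Omega_v$.

Hence every point of $\Delta_h(\bar K)$ is a solution, and the splitting field $E$ of this divisor lies in $K^\Lambda$. The group ${\rm Gal}(E/K)$ meets every conjugacy class of $S_n$. It equals $S_n$, since a finite group is never the union of the conjugates of a proper subgroup. ∎

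Let $K^\Lambda_{\rm sym}$ be the compositum of the $S_n$-extensions of $K$ inside $K^\Lambda$, for all $n\ge5$. By a *$\Lambda$-field* we mean a Galois extension $M/K$ with $K^\Lambda_{\rm sym}\subset M\subset K^\Lambda$. Recall from [Po2] that a field is *large* if each smooth curve over it that has a rational point has infinitely many.

**Corollary 3.4.** *Let $M$ be a $\Lambda$-field.*

*a) For $v\ne v_0$, we have $G_M\cap D_v=\Pi_v$.*

*b) For $v\ne v_0$, the space $T_v=G_K/G_MD_v$ of places of $M$ over $v$ is a Cantor space.*

*c) Let $V$ be a smooth geometrically irreducible $M$-variety that has a $\Lambda_v$-point for every $v\neq v_0$ and every $K$-embedding $M\to\Lambda_v$. Then $V(M)$ is Zariski dense. In particular, $M$ is large.*

*Proof.* a) Let $L/K_v$ be finite Galois with $L\subset\Lambda_v$. On $\mathbb A^1$ take $\Omega_v=\{a\in\Lambda_v:K_v(a)\supset L\}$, which is open by Krasner's lemma, and impose no condition elsewhere. By Theorem 3.3 there is a solution in $M$, so $L\subset MK_v$. Thus $MK_v=\Lambda_v$.

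b) Replacing $\Lambda_v$ by $K_v$ preserves admissibility. So $M$ contains extensions of $K$ of arbitrarily large degree in which $v$ splits completely. Hence the metrizable profinite space $T_v$ is infinite. Being homogeneous, it has no isolated points.

c) The hypothesis passes to dense open subsets, so it suffices to find one point when $V$ is affine. Descend $V$ to a finite Galois extension $F/K$ inside $M$. Its Weil restriction to $K$ is smooth and geometrically irreducible, and has points over each $\Lambda_v$. Theorem 3.3 gives it a point over some $E\subset M$, and so $V(FE)\neq\emptyset$. ∎

Let $M$ be a $\Lambda$-field, and put $\Pi=G_M$. For each $v\ne v_0$ choose a continuous section $\sigma_v:T_v\to G_K$ [Se, I, §1.2]. Define
$$\phi:\ P=\coprod_{v\ne v_0}\ \coprod_{t\in T_v}\Pi_v\longrightarrow\Pi,\qquad \phi_{v,t}(u)=\sigma_v(t)\,u\,\sigma_v(t)^{-1}.$$
This is a family in the sense of Section 2, because $\Pi_v\subset I_v$ for almost all $v$ and a finite extension of $K$ ramifies at only finitely many places. Since $G_K=\Pi\,\sigma_v(T_v)D_v$, every $G_K$-conjugate of $\Pi_v$ is $\Pi$-conjugate to some $\phi_{v,t}(\Pi_v)$.

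We now solve embedding problems with prescribed behavior at all places. As in [MB2], we do so by finding points on a quotient of a linear representation.

**Proposition 3.5.** *Let $(\alpha,f)$ be a finite embedding problem for $\Pi$, and let $\psi:P\to\Gamma$ satisfy $f\psi=\alpha\phi$. Assume that either*

*a) $\psi$ is surjective, or*

*b) ${\rm Gal}(M/K)$ has a non-trivial finite normal subgroup $\Sigma$.*

*Then there is a proper solution $\beta$ such that $\beta\phi$ is $N$-equivalent to $\psi$.*

*Proof. Step 1: Descent to a number field.* Given $v\neq v_0$ and $\sigma\in G_K$, write $\sigma=g\,\sigma_v(t)\,d$ with $g\in\Pi$ and $d\in D_v$. Pick $\gamma\in\Gamma$ over $\alpha(g)$. Let $\Theta_v(\sigma)$ be the $N$-conjugacy class of the homomorphism
$$\Pi_v\to\Gamma,\qquad u\mapsto\gamma\,\psi_{v,t}(dud^{-1})\,\gamma^{-1}.$$
By Corollary 3.4(a), any other decomposition replaces $(g,d)$ by $(g\phi_{v,t}(w),\,w^{-1}d)$ with $w\in\Pi_v$. Replacing $\gamma$ by $\gamma\psi_{v,t}(w)$ then gives the same homomorphism. So $\Theta_v(\sigma)$ is well defined.

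This class is locally constant in $(g,t,d)$. It is therefore locally constant in $\sigma$, since $\Pi\times T_v\times D_v\to G_K$ is a quotient map. It is trivial for almost all $v$. Hence there is an open normal subgroup $U\subset G_K$ such that every $\Theta_v$ factors through $G_K/U$ and $U\cap\Pi\subset\ker\alpha$.

Write $\Pi U=G_F$, so that $F\subset M$ is finite Galois over $K$. In case (b), shrink $U$ so that $\Sigma$ acts faithfully on $F$. Extend $\alpha$ to $G_F$ by making it trivial on $U$. The group $G=\Gamma/N$ acts on $N$-conjugacy classes of homomorphisms, and we have:

1. The members of $\Theta_v(\sigma)$ lift $u\mapsto\alpha(\sigma u\sigma^{-1})$.
2. $\Theta_v(g\sigma)=\alpha(g)\Theta_v(\sigma)$ for $g\in G_F$.
3. For $d\in D_v$, the class $\Theta_v(\sigma d)$ consists of the maps $u\mapsto\theta(dud^{-1})$ with $\theta\in\Theta_v(\sigma)$.

*Step 2: Auxiliary places.* Choose distinct finite places $v_c\ne v_0$, one for each $c\in N$, such that $D_{v_c}\subset U$, $\Pi_{v_c}\subset I_{v_c}$, and $\psi_{v_c}$ is trivial. Let $\theta_c:D_{v_c}\to N$ be the unramified homomorphism that sends a Frobenius element $u_c$ to $c$.

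Let $\Lambda'$ be the admissible collection obtained by replacing each $\Lambda_{v_c}$ by $K_{v_c}$, and put $\Pi'_v=G_{\Lambda'_v}$. All conjugates of these groups lie in $G_F$. Define $\Theta'_{v_c}(\sigma)$ to be $\alpha(\sigma)[\theta_c]$ for $\sigma\in G_F$, and to be trivial for $\sigma\notin G_F$. At the other places put $\Theta'_v=\Theta_v$. The classes $\Theta'_v(\sigma)$ still satisfy (1)–(3), and they restrict to $\Theta_v(\sigma)$ on $\Pi_v$.

*Step 3: A variety.* Let $Y$ be the open subset of the regular representation of $\Gamma$ over $K$ on which the coordinates are distinct. Then $\Gamma$ acts freely on $Y$, and $G$ acts on $X=Y/N$. The functions $x:G_K/U\to X$ satisfying $x(g\sigma)=\alpha(g)x(\sigma)$ for all $g\in G_F$ form a variety isomorphic to $X^{[F:K]}$. Let $V$ be its $K$-form with Galois action
$$(\tau*x)(\sigma)=\tau\big(x(\sigma\tau)\big).$$
It is smooth and geometrically irreducible.

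For $x\in V(\bar K_v)$ and $u\in\Pi'_v$, we have $(u*x)(\sigma)=\alpha(\sigma u\sigma^{-1})\,u(x(\sigma))$. So $x$ lies in $V(\Lambda'_v)$ exactly when, for each $\sigma$, a point $y\in Y(\bar K_v)$ over $x(\sigma)$ satisfies
$$u(y)=\theta(u)^{-1}y\qquad(u\in\Pi'_v)$$
for some lift $\theta$ of $u\mapsto\alpha(\sigma u\sigma^{-1})$. The $N$-conjugacy class of $\theta$ does not depend on $y$, and we denote it by $[x]_\sigma$. Put
$$\Omega_v=\{x\in V(\Lambda'_v):\ [x]_\sigma=\Theta'_v(\sigma)\text{ for all }\sigma\}.$$
By (2), it suffices to impose this condition on a set of representatives of $G_F\backslash G_K$, and the values of $x$ there can be chosen independently.

We check that the sets $\Omega_v$ form a local datum for $\Lambda'$.

- They are non-empty. By Hilbert's Theorem 90, the vectors satisfying the displayed equation for a given $\theta$ make up a $\Lambda'_v$-form of the regular representation. So some of them lie in $Y$.
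- They are open. Nearby points of $X(\bar K_v)$ have nearby lifts to $Y$. These give the same $\theta$, because $\Pi'_v$ acts by isometries and $\Gamma$ acts freely.
- They are $D_v$-stable. If $y$ lies over $x(\sigma d)$ and gives $\theta$, then $d(y)$ lies over $(d*x)(\sigma)$ and gives $u\mapsto\theta(d^{-1}ud)$. Now use (3).
- For almost all $v$, they contain the integral points. For such a point, the coordinates of $y$ are integral with distinct residues. The group $\Pi'_v\subset I_v$ fixes these residues, so $\theta$ is trivial.

*Step 4: The solution.* Theorem 3.3 gives an $S_n$-extension $E\subset K^{\Lambda'}\subset K^\Lambda$ with $n\ge5$, and a solution $x\in V(E)$. Thus $FE\subset M$. Choose $y\in Y(\bar K)$ over $x(1)$. Since $x$ is fixed by $G_{FE}$, the rule $g(y)=\beta(g)^{-1}y$ defines a homomorphism $\beta:G_{FE}\to\Gamma$ with $f\beta=\alpha$.

For $\sigma\in G_K$, the conjugate $\sigma^{-1}*x$ lies in $\Omega_v$, and $\sigma^{-1}(y)$ lies over $(\sigma^{-1}*x)(\sigma)$. Hence
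$$\big(u\mapsto\beta(\sigma u\sigma^{-1})\big)\in\Theta'_v(\sigma).\tag{$**$}$$
Taking $\sigma=\sigma_v(t)$ shows that $\beta\phi$ is $N$-equivalent to $\psi$.

It remains to show that $\Gamma_1=\beta(\Pi)$ equals $\Gamma$. By $(**)$, the element $\beta(u_c)$ is $N$-conjugate to $c$. So $\beta(G_{FE})\cap N$ meets every conjugacy class of $N$, and hence equals $N$. Thus $\beta(G_{FE})=\Gamma$. Since $\Pi$ is normal in $G_{FE}$, the subgroup $\Gamma_1$ is normal in $\Gamma$.

In case (a), $\Gamma_1$ contains conjugates of the groups $\psi_{v,t}(\Pi_v)$. These groups generate $\Gamma$, so $\Gamma_1=\Gamma$.

In case (b), let $\rho\in G_K$ lie over a non-trivial element of $\Sigma$. Then $\rho\notin G_F$, so $\beta(\rho u_c\rho^{-1})=1$ by $(**)$. The normal subgroups $\Sigma$ and ${\rm Gal}(M/F)$ of ${\rm Gal}(M/K)$ intersect trivially, and therefore commute. Hence $\rho u_c\rho^{-1}\equiv u_c\pmod\Pi$, and so $\beta(u_c)\in\Gamma_1$. It follows that $N\subset\Gamma_1$. Since $f(\Gamma_1)=G$, we conclude that $\Gamma_1=\Gamma$. ∎

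## Section 4. Main results.

We first prove the free product theorem, and then apply it to unramified and tamely ramified extensions. Throughout, $K$ is a number field.

**Theorem 4.1.** ("Profinite Riemann Existence Theorem") *Let $\Lambda$ be admissible, let $M=K^\Lambda$, and let $T_v$ be the space of places of $M$ over $v$.*

*a) The field $M$ is large. For suitable continuous sections $\sigma_v:T_v\to G_K$, the natural map*
$$\coprod_{v\ne v_0}\ \coprod_{t\in T_v}\sigma_v(t)\,G_{\Lambda_v}\,\sigma_v(t)^{-1}\longrightarrow G_M$$
*is an isomorphism of profinite groups.*

*b) The group $G_M$ is free of countably infinite rank if and only if every $G_{\Lambda_v}$ is projective and, for each prime $\ell$, some $\Lambda_v$ has a cyclic extension of degree $\ell$.*

*Proof.* By Corollary 3.4, $M$ is large and the $T_v$ are Cantor spaces. Start with any sections, and let $\phi$ be the associated map. Condition (a) of Theorem 2.2 holds by the definition of $K^\Lambda$. Each $\phi^c$ is the map associated to the sections $c_v\sigma_v$, so condition (b) holds by Proposition 3.5(a). This proves part (a), and part (b) then follows from Proposition 2.3. ∎

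For an infinite Galois extension, we say that a prime has even ramification index if it does so in some finite Galois subextension.

**Theorem 4.2.** *Let $K_\infty/K$ be a Galois extension in which almost every prime has even ramification index. Let $M$ be the maximal extension of $K_\infty$ that is unramified at all finite primes.*

*a) The field $M$ is large, and $G_M$ is the free product of inertia groups, one over each finite prime of $M$.*

*b) If $K_\infty/K$ is abelian, then $G_M$ is free of countably infinite rank. This applies to $K^{\rm ab}$, to the maximal cyclotomic extension of $K$, and to the compositum of the quadratic extensions of $K$.*

*In particular, the maximal unramified extension of $\mathbb Q^{\rm ab}$ has free absolute Galois group.*

*Proof.* a) Take $\Lambda_v=K_\infty K_v^{\rm nr}$ for finite $v$, and $\Lambda_v=\mathbb C$ for archimedean $v$. For odd $v$, a Galois extension of $K_v^{\rm nr}$ of even degree contains the quadratic extension, since its wild part has odd degree and its tame part is cyclic. So $\Lambda$ is admissible. The conjugates of the groups $\Pi_v=I_v\cap G_{K_\infty}$ are exactly the inertia groups of $K_\infty$. Hence $K^\Lambda=M$, and Theorem 4.1(a) applies.

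b) The group $I_v$ is projective, because $K_v^{\rm nr}$ has cohomological dimension $1$ [Se, II, §3.3]. So each $\Pi_v$ is projective.

Given $\ell$, choose a finite place $v\nmid\ell$ and put $q=|k_v|$. Frobenius acts on the tame quotient $\mathbb Z_\ell$ of $I_v$ as multiplication by $q$. Since $\Pi_v\supset[D_v,D_v]$, the image of $\Pi_v$ in this quotient contains $(q-1)\mathbb Z_\ell$. So $\Pi_v$ has a quotient of order $\ell$, and Theorem 4.1(b) applies.

Finally, each of the three listed fields contains $\sqrt p$ for every rational prime $p$, and so satisfies the ramification hypothesis. ∎

For $K_\infty=\mathbb Q^{\rm ab}$, the local Kronecker–Weber theorem gives $\Lambda_p=\mathbb Q_p^{\rm ab}$ and $\Pi_p=[D_p,D_p]$. This yields the group-theoretic formulation in the introduction.

**Theorem 4.3.** *Let $K^{\rm tame}$ be the maximal extension of $K$ that is at most tamely ramified at every finite prime. Then $K^{\rm tame}$ is large. Its absolute Galois group is the free product of wild inertia groups, one over each finite prime of $K^{\rm tame}$, and is free of countably infinite rank.*

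*Proof.* Let $\Lambda_v$ be the maximal tame extension of $K_v$ for finite $v$, and $\mathbb C$ for archimedean $v$. This collection is admissible, and $K^\Lambda=K^{\rm tame}$. For $v\mid\ell$, the wild inertia group $\Pi_v$ is a non-trivial pro-$\ell$ subgroup of the projective group $I_v$. So both parts of Theorem 4.1 apply. ∎

**Theorem 4.4.** *Let $M$ be the maximal unramified extension of $K^{\rm ab}$. Let $M_0$ be the compositum of $K^{\rm ab}$ with all the $S_n$-extensions of $K$ inside $M$, for $n\ge5$.*

*a) The group ${\rm Gal}(M_0/K^{\rm ab})$ is a direct product of alternating groups.*

*b) The groups $G_{M_0}$ and ${\rm Gal}(M/M_0)$ are both free of countably infinite rank.*

*Proof.* Take $\Lambda$ as in Theorem 4.2, with $K_\infty=K^{\rm ab}$. Then $M_0=K^{\rm ab}K^\Lambda_{\rm sym}$ is a $\Lambda$-field.

a) For an $S_n$-extension $E/K$, the field $EK^{\rm ab}$ is Galois over $K$ and has group $A_n$ over $K^{\rm ab}$. For $n\geq5$ these groups are simple and non-abelian. So the distinct fields of this form are linearly disjoint over $K^{\rm ab}$, which proves (a).

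b) By Theorem 3.3, the product in (a) has at least one factor. Each factor is normal in ${\rm Gal}(M_0/K)$, because its fixed field is a compositum of Galois extensions of $K$. So hypothesis (b) of Proposition 3.5 holds for $M_0$.

Let $(\alpha,f)$ be a finite embedding problem for $G_{M_0}$. The groups $\Pi_v$ are projective, so we may lift each $\alpha\phi_{v,t}$ to $\Gamma$, locally constantly in $t$ and trivially for almost all $v$. This gives $\psi$ with $f\psi=\alpha\phi$. Proposition 3.5 then gives a proper solution $\beta$.

If $\alpha$ factors through ${\rm Gal}(M/M_0)$, then $\alpha\phi$ is trivial, and we may take $\psi$ to be trivial. In that case $\beta$ kills every $G_K$-conjugate of every $\Pi_v$. These conjugates generate $G_M$, so $\beta$ also factors through ${\rm Gal}(M/M_0)$. Iwasawa's theorem now applies to both groups. ∎

*Remarks 4.5.* a) Condition (i) cannot be weakened to $\Lambda_v\supset K_v^{\rm nr}$. For $K=\mathbb Q$ and $\Lambda_p=\mathbb Q_p^{\rm nr}$ at every $p$, Minkowski's theorem gives $K^\Lambda=\mathbb Q$, which is not large.

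b) Take $\Lambda_v=K_v$ on a finite set of places and $\Lambda_v=\bar K_v$ elsewhere. Then Theorem 4.1(a) recovers the description in [FHV] and [Po2] of the absolute Galois group of the maximal extension of $K$ in which those places split completely.

c) Let $M$ be the maximal unramified extension of $\mathbb Q^{\rm ab}$. Each $\mathbb Q_p^{\rm ab}$ is a $C_1$ field, being algebraic over $\mathbb Q_p^{\rm nr}$ [Se, II, §3.3]. So by Corollary 3.4(c), every smooth hypersurface of degree $d\le n$ in $\mathbb P^n_M$ has an $M$-point. Thus the smooth case of Artin's conjecture that $\mathbb Q^{\rm ab}$ is $C_1$ also holds up to an unramified extension.

d) Since this field $M$ is large, Theorems 2.4 and 3.4 of [Ha2] apply to the function field $L$ of any curve over $M$. So $G_L$ and $G_{L^{\rm ab}}$ are quasi-free.
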